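\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\renewcommand{\d}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title{Lossless $\ell^2$ decoupling for polynomial surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guth, Maldague and Oh proved an $\ell^2$ decoupling inequality for surfaces in $\R^3$ in which both the constant and the overlap of the flat sets are $O(\d^{-\e})$. For the graph of an arbitrary polynomial of degree $d$, we prove the critical $(\ell^2,L^4)$ inequality with a constant depending only on $d$ and with overlap $O_d(\log\d^{-1})$. This overlap is optimal. For smooth surfaces we obtain logarithmic overlap for $2\le p\le4$, and we show that the loss $\d^{-\e}$ cannot be replaced by any fixed slower rate.
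\end{abstract}

\maketitle

\section{Introduction}

Let $\mc M_\phi$ be the graph of a real function $\phi$ over $[0,1]^2$, and let
\[
N_\d(\mc M_\phi):=\{(\xi,t):\xi\in[0,1]^2,\ |t-\phi(\xi)|\le\d\}.
\]
For $S\subset\R^2$ we write $f_S$ for the Fourier restriction of $f\in L^2(\R^3)$ to $S\times\R$. The following notion is due to Bourgain, Demeter and Kemp \cite{BDK}.

\begin{definition}
A set $S$ is $(\phi,\d)$-flat if $|\phi(u)-\phi(v)-\nabla\phi(u)\cdot(u-v)|\le\d$ for all $u,v\in S$.
\end{definition}

For smooth $\phi$ and $\e>0$, Guth, Maldague and Oh \cite[Theorem 1.2]{GMO} found $O(\d^{-\e})$-overlapping $(\phi,O_\e(\d))$-flat parallelograms for which $(\ell^2,L^p)$ decoupling holds with constant $O(\d^{-\e})$, $2\le p\le4$. They deduce this from a uniform $L^4$ estimate for polynomials \cite[Theorem 3.1]{GMO}, which has the same two losses. Our main theorem is the sharp form of that estimate.

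\begin{theorem}\label{main}
Let $\phi$ be a polynomial of degree at most $d$ with coefficients bounded by one, and let $0<\d\le1/2$. There is a finite family $\mc S_\d$ of parallelograms in $[0,1]^2$ with the following properties.
\begin{enumerate}
\item $\sum_{S\in\mc S_\d}1_S\le C_d\log\d^{-1}$.
\item Every $S\in\mc S_\d$ is $(\phi,\d)$-flat.
\item If $\widehat f$ is supported in $N_\d(\mc M_\phi)$, then
\begin{equation}\label{L4}
\|f\|_4\le C_d\Big(\sum_{S\in\mc S_\d}\|f_S\|_4^2\Big)^{1/2}.
\end{equation}
\item For such $f$ and $2\le p<4$,
\begin{equation}\label{Lp}
\|f\|_p\le \exp\big(C_d\sqrt{\log\d^{-1}}\big)\Big(\sum_{S\in\mc S_\d}\|f_S\|_p^2\Big)^{1/2}.
\end{equation}
\end{enumerate}
\end{theorem}

There is no curvature hypothesis. Since $\mc S_\d$ contains overlapping sets of different shapes, the usual interpolation between $p=2$ and $p=4$ is not available, and \eqref{Lp} needs its own argument. We do not know whether the constant in \eqref{Lp} can be taken independent of $\d$ for $2<p<4$.

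One can lower a decoupling constant $D$ by repeating sets, at the price of a larger overlap $\Omega$. The quantity that this leaves unchanged is $D^2\Omega$. Theorem \ref{main} gives $D^2\Omega\lesssim\log\d^{-1}$ at $p=4$. This is best possible, and it does not extend to all smooth functions.

\begin{theorem}\label{sharp}
For a family of convex $(\phi,\d)$-flat sets, let $\Omega$ be its maximal overlap and $D$ the best constant in \eqref{L4}.
\begin{enumerate}
\item If $\phi=\xi_1\xi_2$ and $\d$ is dyadic, then every such family has $D^2\Omega\gtrsim\log\d^{-1}$.
\item Let $1\le F(\d)\lesssim_\e\d^{-\e}$ for all $\e>0$. There are a smooth $\phi$ and a sequence $\d_j\to0$ for which every such family has $D^2\Omega\ge F(\d_j)$.
\end{enumerate}
\end{theorem}

The overlap does improve for every smooth surface.

\begin{corollary}\label{smooth}
Let $\phi\in C^k([0,1]^2)$, $k\ge2$. Then (1)--(4) of Theorem \ref{main} hold with constants depending on $\phi$ and $k$, and with an extra factor $\d^{-\frac1k(1-\frac2p)}$ in \eqref{L4} and \eqref{Lp}. In particular, for smooth $\phi$ and $\e>0$, there are $O_{\phi,\e}(\log\d^{-1})$-overlapping $(\phi,\d)$-flat parallelograms with $(\ell^2,L^p)$ decoupling constant $O_{\phi,\e}(\d^{-\e})$ for all $2\le p\le4$.
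\end{corollary}

We also obtain a logarithmic version of the discrete restriction estimate in \cite[Corollary 1.3]{GMO}.

\begin{corollary}\label{discrete}
Let $\phi$ be a polynomial of degree $d$ that is not affine on any line in $\R^2$. If $Z\subset[0,1]^2$ is $\d$-separated, $B$ is a ball of radius $\d^{-d}$, and $2\le p\le4$, then
\[
\Big(\frac1{|B|}\int_B\Big|\sum_{\xi\in Z}a_\xi e^{2\pi ix\cdot(\xi,\phi(\xi))}\Big|^pdx\Big)^{1/p}\le C_\phi(\log\d^{-1})^{1/2}\|a\|_{\ell^2}.
\]
\end{corollary}

\subsection{Comparison with earlier decoupling inequalities}

Bourgain and Demeter proved $\ell^2$ decoupling for positive curvature \cite{BD15} and $\ell^p$ decoupling for nonzero curvature \cite{BD17}. Li and Yang \cite{LY} extended the latter to all smooth surfaces in $\R^3$. For perturbed hyperbolic paraboloids, \cite{GMO} already has logarithmic overlap. Demeter and Wu \cite{DW} proved a bilinear $\ell^2$ decoupling for the hyperbolic paraboloid away from its null directions; see \cite{GLX} for other negatively curved surfaces. Jing and Wu \cite{JW} treated the related problem of additive energy on algebraic surfaces. All these estimates lose an $\e$ in the exponent.

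Better bounds are known under positive curvature. See \cite{GMW} for the parabola and \cite{Sub} for lossless subcritical estimates. For the paraboloid in $\R^3$ and a partition into squares, the $L^4$ constant is of order $(\log\d^{-1})^{1/4}$. This was shown recently by Oliveira and Ramos and by Lai and Xu (see \cite{OR,End}), after the periodic case was settled by Herr and Kwak \cite{HK}. We know of no earlier bound better than $\d^{-\e}$ in \eqref{L4} for negative curvature, even for $\xi_1\xi_2$.

\subsection{Example: the hyperbolic paraboloid}

For $\phi=\xi_1\xi_2$ and dyadic $\d$, the construction in Subsection \ref{constr} shows that \eqref{L4} holds when $\mc S_\d$ consists of all dyadic rectangles of area $\d$ in $[0,1]^2$. This is the family in \cite[Theorem 1.8]{GMO}. So the factor $\d^{-\e}$ in that theorem can simply be deleted.

\subsection{Proof strategy and structure of the paper}

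Section \ref{quad} treats perturbed quadrics. The quantity $\|f\|_4^4$ is an integral over parallelograms, and it is a sum of squares once either side is fixed. We take from \cite{OR} the idea of combining these two kinds of positivity with no loss of constants. Our Gaussian localization is modeled on their variational argument. That argument uses the fact that the two sides are orthogonal, and the hyperbolic case has no such Euclidean structure. We therefore let the Gaussian depend on the directions of the sides. The errors are then charged to flat sets of many eccentricities, and this removes the logarithm from the constant. Near the null directions we use boxes of the kind found in \cite{BMV,GMO}.

In Section \ref{general} we reduce an arbitrary polynomial to perturbed quadrics. The outline is that of \cite{LY}, but we may use only boundedly many steps, each with a bounded loss. Section \ref{cors} contains the proofs of the corollaries, and the appendix proves Theorem \ref{sharp}.

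\subsection{Notation}

Implicit constants may depend on $d$, and $2\le p\le4$ throughout. We write $CR$ for the concentric dilate of $R$, and $\mc P_r$ for the grid of squares of side $r$. We also write $P_Ef$ for $f_E$. We freely use the equivalence of norms on polynomials of bounded degree.

A \emph{polygon} is a Boolean combination of $O(1)$ half-planes. By the boundedness of the Hilbert transform, $\|f_E\|_p\lesssim\sum_i\|f_{E_i}\|_p$ when a polygon $E$ is covered by $O(1)$ polygons $E_i$. We use this without comment. For the same reason, our upper bounds imply their versions with smooth cutoffs adapted to $S$. We also use the Carleson--C\'ordoba inequality \cite{Cor}
\begin{equation}\label{CC}
\Big\|\sum_{\gamma\in\mc P_r}|f_\gamma|^2\Big\|_2\lesssim\|f\|_4^2.
\end{equation}

\section{Perturbed quadrics}\label{quad}

Let $Q_0=[-1,1]^2$. A polynomial $\psi$ of degree at most $d$ is \emph{$\eta$-normal} if it is $|\xi|^2/2$ (the elliptic case) or $\xi_1\xi_2$ (the hyperbolic case), plus monomials of degree at least three with coefficients bounded by $\eta$. The number $\eta$ is always small. Let $H_\xi(U,V)$ be the Hessian form. We say that $g$ \emph{lives over} $E$ if $\widehat g$ is supported in $\{(\xi,t):\xi\in E,\ |t-\psi(\xi)|\le\d\}$.

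Suppose that four points of this set form a parallelogram, whose projection to $\R^2$ has sides $U,V$. Let $\bar H$ be the average of $H$ over the projection. The alternating sum of $\psi$ at the vertices equals $\bar H(U,V)$, so
\begin{equation}\label{res}
|\bar H(U,V)|\le4\d.
\end{equation}

In the hyperbolic case $H_\xi$ has null vectors $v_1=(1,n_1(\xi))$ and $v_2=(n_2(\xi),1)$, with $n_i,\nabla n_i=O(\eta)$ on $10Q_0$. Put $\kappa_i=v_i\cdot\nabla n_i$. We call $\psi$ \emph{regular} if $\sup_{4Q_0}|\kappa_i|\le A_0\inf_{4Q_0}|\kappa_i|$ for $i=1,2$. Here $A_0$ is an absolute constant determined in Section \ref{general}.

\begin{theorem}\label{quadthm}
There is $\eta=\eta(d)>0$ with the following property. Let $\psi$ be $\eta$-normal, and either elliptic or regular hyperbolic. For $0<\d\le1/2$, there is a family of $(\psi,O(\d))$-flat parallelograms, with overlap $O(\log\d^{-1})$ on $Q_0$, such that \eqref{L4} and \eqref{Lp} hold for all functions living over $Q_0$.
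\end{theorem}

\subsection{Construction of the family}\label{constr}

Let $\psi$ be hyperbolic. The \emph{null box} with center $c$ and sides $(a_1,a_2)$ is
\[
B=\{c+s_1a_1v_1(c)+s_2a_2v_2(c):s\in Q_0\}.
\]
Its height is $\hgt B=a_1a_2H_c(v_1,v_2)\sim a_1a_2$. Write $\psi$ in the coordinates $s$, remove its affine part, and divide by $\hgt B$. The result $\psi_B$ has quadratic part $s_1s_2$. Let $\eta(B)$ be the largest modulus of its other coefficients. \emph{Rescaling} $B$ replaces $(\psi,\d,B)$ by $(\psi_B,\d/\hgt B,Q_0)$.

Put $\kappa=\sup_{4Q_0}|\kappa_1|$ and $\ell_\xi(U)=U_2-n_1(\xi)U_1$.

\begin{lemma}\label{geom}
If $\xi,\xi+U\in4Q_0$, then
\begin{equation}\label{ode}
n_1(\xi+U)-n_1(\xi)=\tilde\kappa U_1+O(\eta|\ell_\xi(U)|),
\end{equation}
where $|\tilde\kappa|\lesssim\kappa$, and $|\tilde\kappa|\sim\kappa$ if $\psi$ is regular. A null box with center $c\in4Q_0$ and sides $(a,b)$ has $\eta(B)\gtrsim|\kappa_1(c)|a^2/b$. If $c\in3Q_0$ and $b\lesssim a\lesssim1$, then $\eta(B)\lesssim\eta a+\kappa a^2/b$.
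\end{lemma}

\begin{proof}
The function $u(t)=n_1(\xi+tU)-n_1(\xi)$ satisfies
\[
u'=\kappa_1U_1+(\partial_2n_1)(\ell_\xi(U)-U_1u).
\]
Solving this linear equation gives \eqref{ode}. In the regular case $\kappa_1$ does not change sign, which gives the lower bound on $\tilde\kappa$.

Differentiating $H(v_1,v_1)=0$ along $v_1$ gives
\begin{equation}\label{cubic}
D^3\psi(v_1,v_1,v_1)=-(2+O(\eta))\kappa_1,
\end{equation}
and hence the lower bound on $\eta(B)$. For $v=v_1(c)$ and $|s|\le1/2$, \eqref{ode} shows that $H_{c+sv}(v,v)=O(\kappa)$. So $\partial_v^i\psi(c)=O(\kappa)$ for $i\ge3$, and the coefficient of $s_1^i$ in $\psi_B$ is $O(\kappa a^2/b)$. For $j\ge1$ and $i+j\ge3$, the coefficient of $s_1^is_2^j$ is $O(\eta a^{i-1}b^{j-1})=O(\eta a)$.
\end{proof}

Suppose that $\kappa a^2\lesssim b\lesssim a\lesssim1$. By \eqref{ode}, $n_1$ varies by $O(b/a)$ on the part in $4Q_0$ of a fixed dilate of a null box with sides $\sim(a,b)$. So if such dilates of two such boxes meet in $4Q_0$, each box lies in a bounded dilate of the other. A maximal packing therefore gives a cover $\mc R(a,b)$ of $Q_0$ by null boxes with sides $(a,b)$ and centers in $Q_0$, whose fixed dilates have bounded overlap on $4Q_0$.

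Let $a_*=\min(1,(\d/\kappa)^{1/3})\ge\d^{1/3}$. Define $\mc S_\d$ to be the union of the covers
\[
\mc R(a,\d/a),\qquad a=2^l\d^{1/2}\le a_*,\quad l\ge0,
\]
and of the corresponding covers with the two coordinates exchanged. Its overlap is $O(\log\d^{-1})$. Its members are $(\psi,O(\d))$-flat by Lemma \ref{geom}.

\subsection{Properties of the family}

It is convenient to have an affine invariant version of $\mc S_\d$. A \emph{tile} is a null box $S$ with $\hgt S=\d$ and $\eta(S)\le1$. Tiles are parametrized by $(c,a_1)$. Rescaling preserves tiles and the measure $dS=|S|^{-1}dc\,da_1/a_1$. Put
\[
X_B(g)=\int_{S\subset4B}\|g_S\|_p^2\,dS,\qquad X(g)=X_{Q_0}(g).
\]
Let $\nu_a(E)$ be the part of the integral $X(g)$ where $c\in E$ and $a\le a_1<2a$. The letter $\theta$ always ranges over $\mc P_{\d^{1/2}}$.

By Lemma \ref{geom}, there is $c_1>0$ such that every null box of height $\d$, with center in $2Q_0$ and $\d^{1/2}\le a_1\le2c_1a_*$, is a tile in $4Q_0$. Fix $\d_1$ with $\d_1^{3/8}\le c_1\d_1^{1/3}$. Theorem \ref{quadthm} is trivial for $\d\gtrsim1$, so we assume that $\d\le\d_1$.

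\begin{lemma}\label{tiles}
Let $g$ live over $Q_0$. If $\d^{1/2}\le a\le c_1a_*$ and $R\in\mc R(a,\d/a)$, then $\|g_R\|_p^2\lesssim\nu_a(2R)$. In particular, $\|g_\theta\|_p^2\lesssim\nu_{\d^{1/2}}(C\theta)$. If $\psi$ is regular, then $X(g)\lesssim\sum_{R\in\mc S_\d}\|g_R\|_p^2$.
\end{lemma}

\begin{proof}
Cover $R\cap Q_0$ by $O(1)$ translates $R'$ of a small dilate of $R$. The tiles with $c\in R'$ and $a\le a_1<2a$ all contain $R'$, and they have measure $\sim1$. Averaging $\|g_{R'}\|_p^2\lesssim\|g_S\|_p^2$ over them gives the first claim.

If $\psi$ is regular, a tile $S\subset4Q_0$ with $a_1\ge a_2$ has $a_1\lesssim a_*$, by the lower bound on $\eta(S)$. So $S\cap Q_0$ is covered by $O(1)$ members of a cover $\mc R(a,\d/a)\subset\mc S_\d$ with $a\sim a_1$. Each member is used by a set of tiles of measure $O(1)$. The case $a_1\le a_2$ is symmetric.
\end{proof}

\subsection{The sector estimate}

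Until Subsection \ref{subcrit} we take $p=4$. In the hyperbolic case let $\Gamma_A=\{U:A^{-1}\le|U_1/U_2|\le A\}$. In the elliptic case let $\Gamma_A=\R^2$. The constant $A\ge4$ will be fixed in Subsection \ref{null}, in terms of $d$. Until then implicit constants may depend on it.

\begin{proposition}\label{sector}
If $\eta$ is small in terms of $d$ and $A$, and $g$ lives over $Q_0$, then
\begin{equation}\label{sec1}
\big\|P_{\Gamma_A}|g|^2\big\|_2\lesssim(\log\d^{-1})^{1/2}\sum_\theta\|g_\theta\|_4^2.
\end{equation}
In the hyperbolic case we also have, with $w(S)=\d^{1/2}/\operatorname{diam}S\lesssim1$,
\begin{equation}\label{sec2}
\big\|P_{\Gamma_A}|g|^2\big\|_2^2\lesssim X(g)\int_{S\subset4Q_0}w(S)\|g_S\|_4^2\,dS.
\end{equation}
\end{proposition}

For the exact elliptic paraboloid, \eqref{sec1} is the result of \cite{OR,End}. Both estimates follow from one self-improving inequality. Let $r_k=2^k\d^{1/2}$ and $s_k=2^{-k/2}\d^{1/2}$, and let $N$ be the largest integer with $r_N\le1$. Let $T$ be the Fourier multiplier with symbol $(t-\psi(\xi))/\d$.

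\begin{proposition}\label{key}
Let $C_0\ge1$ and $\e>0$, and let $\eta$ be small in terms of $d,A,C_0,\e$. Let $g$ live over $Q_0$, and let $\mu\ne0$ be a finite positive measure on $\R^2$. Suppose that for $0\le k\le N$, for $\tau,\tau'\in\mc P_{r_k}$, and for all translates $h,h'$ of $g$ or $Tg$,
\begin{align}
\big\|P_{\Gamma_{5A}}(h_\tau\overline{h'_{\tau'}})\big\|_2&\le M\mu(C_0\tau)^{1/2}\mu(C_0\tau')^{1/2},\label{H1}\\
\Big\|\sum_{\gamma\in\mc P_{s_k}}|g_{\tau\cap\gamma}|^2\Big\|_2&\le b_k\,\mu(C_0\tau).\label{H2}
\end{align}
Then $\|P_{\Gamma_A}|g|^2\|_2^2\le\big(\e M^2+C\sum_kb_k^2\big)\|\mu\|^2$, where $C=C(d,A,C_0,\e)$.
\end{proposition}

We postpone its proof to the next subsection. The following observation will be used several times. If $h,h'$ live over $E,E'$, then
\begin{equation}\label{swap}
\|h\overline{h'}\|_2^2=\big\langle|h|^2,|h'|^2\big\rangle.
\end{equation}
A horizontal frequency $V$ contributes to the right side only if \eqref{res} holds for some $\xi,\xi+V\in E$ and $\xi+U,\xi+U+V\in E'$. We call such $V$ a \emph{common frequency}. Small ones are handled by the following consequence of the triangle inequality:
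\begin{equation}\label{low}
\big\|P_{\{|V|\lesssim\d^{1/2}\}}|h|^2\big\|_2\lesssim\sum_\theta\|h_\theta\|_4^2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{sector}]
For \eqref{sec1}, let $\mu$ place the mass $(\log\d^{-1})^{1/2}\|g_\theta\|_4^2$ at the center of each $\theta$. For \eqref{sec2}, fix $\lambda>0$ and let $\mu$ be the image of
\[
(\lambda w(S)+\lambda^{-1})\|g_S\|_4^2\,1_{S\subset4Q_0}\,dS
\]
under the map sending a tile to its center. It suffices to prove $\|P_{\Gamma_A}|g|^2\|_2\lesssim\|\mu\|$ in each case, and then to optimize in $\lambda$. Let $\mc D$ be the best constant in this inequality over all $\eta$-normal $\psi$ of the given type, all $g$, and all $\d\in[\d_*,\d_1]$, where $\d_*>0$ is arbitrary. Since $\|g_\theta\|_4^2\lesssim\mu(C\theta)$, the number $\mc D$ is finite, and the inequality is trivial if $\d\gtrsim1$.

We check \eqref{H1} with $M\lesssim1+\mc D$. Over a tile or a square $\theta$, the symbol of $T$ becomes, after an affine map, a bounded polynomial on a bounded set. So $\|(Tg)_S\|_4\lesssim\|g_S\|_4$, and likewise for $\theta$. Let $u$ be a bounded combination of $O(1)$ polygonal restrictions of translates of $g$ and $Tg$. Suppose that $u$ lives over a square $\tau$ of side $r\in[\d^{1/2},c]$, where $c$ is small. In the hyperbolic case there are $O(1)$ null boxes $B\supset\tau$, with sides $\sim r$ and $\hgt B\ge\d/\d_1$, such that each $U\in\Gamma_{7A}$ lies in $\Gamma_A$ in the coordinates of one of them. They satisfy $\eta(B)\le Cr\eta\le\eta$. In the elliptic case a single parabolic rescaling plays the same role. Rescaling changes $w$ by a bounded factor, so
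\begin{equation}\label{local}
\big\|P_{\Gamma_{7A}}|u|^2\big\|_2\lesssim\mc D\mu(C\tau).
\end{equation}
After a bounded subdivision, the squares in \eqref{H1} have side $r\ll c$. In the elliptic case, use \eqref{local} and H\"older's inequality. In the hyperbolic case, use \eqref{local} and polarization if $\operatorname{dist}(\tau,\tau')\le Cr$. Otherwise, either the left side of \eqref{H1} vanishes or $\tau-\tau'\subset\Gamma_{6A}$. In the latter case \eqref{res} shows that a common frequency satisfies $V\in\Gamma_{7A}$ or $|V|\lesssim\d/r$. Then \eqref{swap}, \eqref{low} and \eqref{local} give \eqref{H1}.

We turn to \eqref{H2}. If $\tau\cap Q_0$ is partitioned into polygons $R$, and each $\gamma$ meets $O(1)$ of them, then \eqref{CC} bounds the left side by $C\sum_R\|g_R\|_4^2$. For the first measure we use the squares $\theta$, and get $b_k\sim(\log\d^{-1})^{-1/2}$. For the second we use $\mc R(a,\d/a)$ with $a=2^l\d^{1/2}$ and $0\le l\le k/4$. Here $a\le\min(r_k,\d^{3/8})$ and $\d/a\ge s_k$. By Lemma \ref{tiles}, the left side is $O(\nu_a(C\tau))$ for \emph{each} such $a$. Taking $l=0$, or averaging over $l$, we get
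\[
b_k\sim\min\Big(\frac1\lambda,\frac\lambda{k+1}\Big).
\]
In both cases $\sum b_k^2\lesssim1$. Proposition \ref{key} now gives $\mc D^2\le C\e\mc D^2+C_\e$, so $\mc D\lesssim1$.
\end{proof}

In the elliptic case, \eqref{sec1} involves a single partition, so it interpolates with the $L^2$ estimate. Taking $N+1$ distinct translates of the grid $\mc P_{\d^{1/2}}$ proves Theorem \ref{quadthm} in that case.

\subsection{The Gaussian iteration}

We prove Proposition \ref{key}. Implicit constants may depend on $C_0$. Let $\varphi$ be a smooth radial function on $\R^2$ with $1_{\{|U|\le1\}}\le\varphi\le1_{\{|U|<2\}}$. For $\zeta=(U,\zeta_3)\in\R^3$, put
\[
F_\zeta(m)=\int\widehat g\big((m,t)+\tfrac\zeta2\big)\overline{\widehat g\big((m,t)-\tfrac\zeta2\big)}\,dt,
\]
so that $\int F_\zeta=\widehat{|g|^2}(\zeta)$. Define
\[
\Lambda[\sigma]=\iiint\sigma(z,U,V)F_\zeta(z+\tfrac V2)\overline{F_\zeta(z-\tfrac V2)}\,dz\,dV\,d\zeta.
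\]
This is an integral over parallelograms in the support of $\widehat g$. Their projected vertices are
\[
\xi^1=z+\tfrac{U+V}2,\quad\xi^2=\xi^1-U,\quad\xi^3=\xi^1-V,\quad\xi^4=\xi^1-U-V,
\]
and the factors at $\xi^2,\xi^3$ are conjugated. Hence
\begin{equation}\label{sym}
\Lambda[\sigma^*]=\Lambda[\sigma],\qquad\sigma^*(z,U,V):=\sigma(z,V,U).
\end{equation}
Also $\Lambda[\sigma]\ge0$ if, for each $U\ne0$, $\sigma$ is a positive semidefinite kernel in the variables $(m,m')=(z+\frac V2,z-\frac V2)$.

We allow symbols to depend on an extra unit vector $e$. It is held fixed when we differentiate, and it is set equal to $U/|U|$ before we apply $\Lambda$ or $*$. Put
\[
\mathfrak m_k=\prod_{i=1}^4\mu\big(\{\xi:|\xi-\xi^i|\le3C_0r_k\}\big)^{1/4}.
\]
We write $\sigma=O_k(K)$ if, for $|\nu|\le10$, all $j$, and all vertices in $10Q_0$,
\[
r_k^{|\nu|}\,|\partial^\nu_{z,U,V}\sigma|\lesssim_jK\,\mathfrak m_k^{-1}\Big(1+\frac{|U|+|V|}{r_k}\Big)^{-j}.
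\]
Note that $\sigma=O_{k+1}(K)$ implies $\sigma=O_k(K)$.

\begin{lemma}\label{forms}
Let $\sigma=O_k(1)$. If $|a(U)|\le1_{\Gamma_{5A}}(U)$, then $|\Lambda[a(U)\sigma]|\lesssim M^2\|\mu\|$. This remains true if one of the four copies of $g$ is replaced by $Tg$. Moreover,
\[
|\Lambda[\varphi(U/s_k)\sigma]|+|\Lambda[\varphi(V/s_k)\sigma]|\lesssim b_k^2\|\mu\|.
\]
\end{lemma}

\begin{proof}
Restrict each $\xi^i$ to a square $\tau_i\in\mc P_{r_k}$. Let $Rr_k$ be the diameter of their union, and let $\mu_i=\mu(C_0\tau_i)$. If $\mu_i=0$, then $g_{\tau_i}=0$ by \eqref{H2}. Multiply $\sigma$ by bumps adapted to the $2\tau_i$, and expand it in a Fourier series in $(\xi^1,\xi^2,\xi^3)$. The coefficients are functions of $e$, and their sup norms sum to $O(R^{-10}\prod\mu_i^{-1/4})$. The exponentials replace $g_{\tau_i}$ by translates $h_i$. So each term is a pairing of $h_1\overline{h_2}$ with $h_3\overline{h_4}$ through a bounded multiplier in $U$. For the first claim, \eqref{H1} bounds this pairing by $M^2\prod\mu_i^{1/2}$.

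For the second claim, decompose each $h_i$ over $\gamma_i\in\mc P_{s_k}$. The factor $\varphi(U/s_k)$ forces $\gamma_1$ to be within $O(s_k)$ of $\gamma_2$, and $\gamma_3$ within $O(s_k)$ of $\gamma_4$. By the Cauchy--Schwarz inequality, the pairing is
\[
\lesssim\prod_{i=1}^4\Big\|\sum_\gamma|h_{i,\gamma}|^2\Big\|_2^{1/2}\le b_k^2\prod_{i=1}^4\mu_i^{1/2}.
\]
The factor $\varphi(V/s_k)$ instead ties $\gamma_1$ to $\gamma_3$ and $\gamma_2$ to $\gamma_4$. Having noted this, we remove it by Fourier inversion, which translates $h_1$ and $h_3$. We are left with $\sum\|h_{1,\gamma_1}h_{2,\gamma_2}\|_2\|h_{3,\gamma_3}h_{4,\gamma_4}\|_2$, which obeys the same bound. Finally, $\sum_{\tau_1,\dots,\tau_4}R^{-10}\prod\mu_i^{1/4}\lesssim\|\mu\|$.
\end{proof}

For a positive definite form $q$ on $\R^2$, let $G_q=(\det q)^{1/2}e^{-\pi q}$ and
\[
K_q(m,m')=\int\frac{G_q(m-c)G_q(m'-c)}{G_q*\mu(c)}\,dc.
\]
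The quadratic form of this kernel is $F\mapsto\int|G_q*F|^2/(G_q*\mu)$. If $q\le q'$, then $G_q$ is the convolution of $G_{q'}$ with a probability measure. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{dp}
\|\mu\|^{-1}\le K_q\le K_{q'}
\end{equation}
in the sense of positive semidefinite kernels. This is the data processing inequality for the $\chi^2$-divergence. Define
\begin{equation}\label{Theta}
\Theta_q=e^{-\frac\pi2q(U)}K_q(z+\tfrac V2,z-\tfrac V2)=(\det q)^{1/2}\int\frac{e^{-\frac\pi2\Sigma_q(c)}}{\mu_q(c)}\,dc,
\end{equation}
where $\mu_q=e^{-\pi q}*\mu$ and
\[
\Sigma_q(c)=\sum_iq(\xi^i-c)=4q(z-c)+q(U)+q(V).
\]
Thus $\Theta_q$ is symmetric in $U$ and $V$.

Let $\beta=(\omega,\omega')$ be a pair of lines through the origin. We identify nonzero vectors with the lines they span. Fix a smooth symmetric function $0\le\chi(\beta)\le1$. It equals one if both lines lie in $\Gamma_{2A}$ and make an angle at least $1/A$. It vanishes unless both lie in $\Gamma_{3A}$ and make an angle at least $1/(2A)$. Write $\Theta_{s,t}$ for $\Theta_q$ with $q=x^2/s^2+y^2/t^2$, where $(x,y)$ are coordinates with respect to unit vectors in $\omega,\omega'$. Put
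\[
E_k=\chi(\beta)\int_{r_k}^{2r_k}\Theta_{t,t}\frac{dt}t,\qquad I_k=\chi(\beta)\int_{r_k}^{2r_k}(\Theta_{2t,t}-\Theta_{t,2t})\frac{dt}t,
\]
\[
J_k=\varphi(U/r_k)\varphi(V/r_k)\sum_{k\le j<N}I_j.
\]
If $U\in\omega$, then $q(U)$ does not depend on the second index of $\Theta_{s,t}$. So for $U\in\omega$, \eqref{dp} shows that
\begin{equation}\label{pos}
E_k-E_{k+1}+I_k=\chi\int_{r_k}^{2r_k}\big[(\Theta_{t,t}-\Theta_{t,2t})+(\Theta_{2t,t}-\Theta_{2t,2t})\big]\frac{dt}t
\end{equation}
is a positive semidefinite kernel. The term $I_k$ is odd under the exchange of $\omega$ and $\omega'$, so it will nearly cancel by \eqref{sym}. The corrector $J_k$ prevents a small parallelogram from causing an error at every larger scale.

Call a family of symbols $u(\beta)$ \emph{$k$-admissible} if it vanishes off the support of $\chi$, and
\[
u(\beta)=O_k(1),\qquad u(\beta)-u(\beta')=O_k(|\beta-\beta'|).
\]

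\begin{lemma}\label{adm}
The families $E_k$, $I_k$ and $J_k$ are $k$-admissible.
\end{lemma}

\begin{proof}
Suppose that $q\sim r_k^{-2}|\cdot|^2$. For each $i$, restrict the integral defining $\mu_q$ to the ball around $\xi^i$ used in $\mathfrak m_k$. On that ball, $q(\xi-c)\le1.2\,q(\xi^i-c)+O(1)$. Taking the geometric mean over $i$ gives
\begin{equation}\label{den}
\mu_q(c)^{-1}\lesssim\mathfrak m_k^{-1}e^{0.3\pi\Sigma_q(c)}.
\end{equation}
Derivatives in $(z,U,V)$ fall only on the numerator in \eqref{Theta}. The remaining factor $e^{-0.2\pi\Sigma_q}$ gives $\Theta_q=O_k(1)$.

The numerator is also smooth in $\beta$. For the denominator we use monotonicity. Let $W(q)\ge0$ be increasing in $q$, and suppose that $e^{-2\e}q\le q'\le e^{2\e}q$. Put $\varpi(t)=W(q/t^2)$, a decreasing function. Then
\begin{equation}\label{mono}
\int_r^\infty|W(q/t^2)-W(q'/t^2)|\frac{dt}t\le\int_r^\infty\big(\varpi(e^{-\e}t)-\varpi(e^\e t)\big)\frac{dt}t\le2\e\,\varpi(e^{-\e}r).
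\end{equation}
Apply this to $W(q)=\mu_q(c)^{-1}$ with $\e=C|\beta-\beta'|$, which we may assume is at most $0.01$. Use it on $O(1)$ intervals $[r,1.01r]$ covering $[r_k,2r_k]$, bounding the numerator by its supremum on each. The gap between the exponents $0.5$ and $0.3$ absorbs these changes of $q$. This proves the claim for $E_k$ and $I_k$, for any value of $C_0$.

For $J_k$ we have $|U|,|V|\le2r_k$. We use the bounds just proved, with a larger $C_0$. A derivative of $I_j$ of order $|\nu|\ge1$ is $O(r_j^{-|\nu|}\mathfrak m_k^{-1})$, and
\[
I_j(z,U,V)-I_j(z,0,0)=O(2^{k-j}\mathfrak m_k^{-1}).
\]
The same bounds hold for the Lipschitz constants in $\beta$, and they are summable over $j\ge k$. It remains to consider $\sum_jI_j(z,0,0)$. Here $W(q)=\Theta_q(z,0,0)=K_q(z,z)$ is increasing in $q$ by \eqref{dp}. So \eqref{mono} with $\e=\log2$ bounds the sum by $C\mathfrak m_k^{-1}$. With $\e=C|\beta-\beta'|$, it gives the Lipschitz bound.
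\end{proof}

We now choose $\omega'$ conjugate to $\omega$. For $a\in\R^2$, let $a'$ be the nearest point of $10Q_0$, and let $e^a$ be the line $\{V:H_{a'}(e,V)=0\}$. It is $O(\eta)$-Lipschitz in $a$. Put $\e_k=(\eta r_k)^{1/2}$ and $R_k=r_k/\e_k$, so that $\eta R_k=\e_k$. With $\Psi_k(z)=R_k^{-2}e^{-\pi|z|^2/R_k^2}$, define
\[
\langle u\rangle_k=\int\Psi_k(z-a)\,u(z,U,V;e,e^a)\,da.
\]
If $u$ is $k$-admissible, then
\begin{equation}\label{avg}
\langle u\rangle_k=O_k(1),\quad\langle u\rangle_{k+1}-\langle u\rangle_k=O_k(\e_k),\quad\langle u\rangle_k-u(e,e^0)=O_k(\eta).
\end{equation}
To see the second estimate at a point $z=z_0$, subtract $u(e,e^{z_0})$ under both integrals.

\begin{lemma}\label{exch}
Let $u$ be $k$-admissible, symmetric in $U,V$, odd under the exchange of $\omega,\omega'$, and zero when $|U|,|V|\le r_k$. If $\lambda_k:=(\e_k+2^{-k/2})^{1/12}$ is small enough, then
\[
|\Lambda[\langle u\rangle_k]|\lesssim(b_k^2+\lambda_kM^2)\|\mu\|.
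\]
\end{lemma}

\begin{proof}
Mollify $u$ in $\beta$ at scale $\lambda_k$, keeping its symmetries. The change is $O_k(\lambda_k)$, which is acceptable by Lemma \ref{forms}. We now have $\partial_\beta^ju=O_k(\lambda_k^{-j})$, and $u$ vanishes unless both lines lie in $\Gamma_{4A}$.

On the support of $u$ we have $1=\varphi(U/s_k)+\varphi(V/s_k)+\Phi$, where $\Phi=(1-\varphi(U/s_k))(1-\varphi(V/s_k))$. The first two terms contribute $O(b_k^2\|\mu\|)$. Let $\sigma=\Phi\langle u\rangle_k$ and
\[
\vartheta=\frac{1-\varphi(2V/r_k)}{2-\varphi(2U/r_k)-\varphi(2V/r_k)}.
\]
On the support of $u$, the denominator is at least one and $\vartheta+\vartheta^*=1$. By \eqref{sym}, $\Lambda[\sigma]=\Lambda[\vartheta(\sigma+\sigma^*)]$. Here $|V|\ge r_k/2$. With $e'=V/|V|$, the symmetries of $u$ give
\[
\vartheta(\sigma+\sigma^*)=(1-\varphi(U/s_k))\int\Psi_k(z-a)\,\vartheta\,\big[u(e,e^a)-u((e')^a,e')\big]\,da.
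\]
By \eqref{res}, $|\bar H(e,e')|\le8\cdot2^{-k/2}$ on the domain of integration of $\Lambda$. One of $e,e'$ lies in $\Gamma_{4A}$ there, so we may insert the factor $1_{\Gamma_{5A}}(U)$.

The bracket is a smooth function of the unit vector $e'$. It vanishes at the two simple zeros of $e'\mapsto H_{a'}(e,e')$. Hence $\vartheta$ times the bracket equals $H_{a'}(e,e')\,O_k(\lambda_k^{-11})$. Write
\[
H_{a'}(e,e')=(H_{a'}-\bar H)(e,e')+\frac{\d}{r_k|U|}\cdot\frac{r_k}{|V|}\cdot\frac{\bar H(U,V)}\d.
\]
The first term is $O(\eta(|z-a|+|U|+|V|))$, with corresponding bounds on its derivatives. After integration in $a$ it gives a symbol $O_k(\e_k\lambda_k^{-11})$. In the second term, the first factor is a function of $U$, bounded by $\d/(r_ks_k)=2^{-k/2}$. The last factor is an alternating sum of the symbol of $T$ at the four vertices. So Lemma \ref{forms} bounds the total by $C\lambda_k^{12}\lambda_k^{-11}M^2\|\mu\|$.
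\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $\tilde E_k=E_k+J_k$ and $u_k=I_k+J_{k+1}-J_k$. Then \eqref{pos} equals $\tilde E_k-\tilde E_{k+1}+u_k$, and Lemma \ref{exch} applies to $u_k$. Since
\[
e^{-\pi|V|^2/4R_k^2}\Psi_k(z-a)=\Psi_k(m-a)^{1/2}\Psi_k(m'-a)^{1/2},
\]
the positivity of \eqref{pos} gives
\[
\Lambda\big[e^{-\pi|V|^2/4R_k^2}\langle\tilde E_k-\tilde E_{k+1}+u_k\rangle_k\big]\ge0.
\]
Deleting the exponential changes the symbol by $O_k(\e_k)$. Let $k_0$ be large. By \eqref{avg} and Lemmas \ref{forms}--\ref{exch},
\begin{equation}\label{step}
\Lambda[\langle\tilde E_{k+1}\rangle_{k+1}]\le\Lambda[\langle\tilde E_k\rangle_k]+C(b_k^2+\lambda_kM^2)\|\mu\|,\qquad k_0\le k<N.
\end{equation}

By \eqref{H2}, $\|g_\tau\|_4^2\lesssim2^{3k}b_k\mu(C_0\tau)$ for $\tau\in\mc P_{r_k}$. This proves the proposition if $N\le k_0$. Otherwise, used in the proof of Lemma \ref{forms}, it gives $|\Lambda[\langle\tilde E_{k_0}\rangle_{k_0}]|\lesssim2^{6k_0}b_{k_0}^2\|\mu\|$. At the other end, $J_N=0$ and $r_N\sim1$. By \eqref{avg} and the first inequality in \eqref{dp},
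\[
\Lambda[\langle\tilde E_N\rangle_N]\ge c\|\mu\|^{-1}\big\|P_{\Gamma_A}|g|^2\big\|_2^2-C\eta M^2\|\mu\|.
\]
Sum \eqref{step}. Since $\sum_{k_0\le k<N}\lambda_k\lesssim\eta^{1/24}+2^{-k_0/24}$, it remains to choose $k_0$ large and $\eta$ small.
\end{proof}

\subsection{Analysis near the null directions}\label{null}

Fix a regular hyperbolic $\psi$. By Lemma \ref{tiles}, the estimate \eqref{L4} in Theorem \ref{quadthm} is a consequence of the next result.

\begin{proposition}\label{hyp}
If $g$ lives over $Q_0$, then $\|g\|_4^2\lesssim X(g)$.
\end{proposition}

In the geometric estimates below, the implicit constants depend only on $d$. We take $A$ large compared with them, then $\eta$ small, and then $\rho>0$ much smaller than $\eta$ and $\d_1$. Multiplicities and norm estimates may depend on all these choices.

Call a null box $B$ \emph{allowed} if $4B\subset4Q_0$, $\eta(B)\le\eta$ and $\hgt B\ge\d/\d_1$. The square $Q_0$ is allowed. If $B$ is allowed, then boxes allowed for $\psi_B$ correspond to boxes allowed for $\psi$. The normalized null vectors of $\psi_B$ correspond to $(1+O(\eta))a_iv_i$. So by \eqref{cubic}, $\psi_B$ is regular with $2A_0$ in place of $A_0$. This change is harmless, because we always rescale from the same $\psi$.

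\begin{proof}
Let $D<\infty$ be the least constant such that $\|g\|_4^2\le DX_B(g)$ whenever $g$ lives over an allowed $B$. Rescale such a $B$ to $Q_0$, and write $X=X(g)$. It suffices to show that
\begin{equation}\label{goal}
\int\big|\widehat{|g|^2}(\zeta)\big|^2d\zeta\lesssim(1+D)X^2,
\end{equation}
since then $D^2\lesssim1+D$. By symmetry we consider only $\zeta=(U,\zeta_3)$ with $|U_2|\le|U_1|\le2$. Put
\[
\alpha_0=\d/a_*^2,\qquad\alpha(\xi,U)=|\ell_\xi(U)/U_1|+\kappa|U_1|+\alpha_0,\qquad L_\alpha=\min(1,\alpha/\kappa).
\]
Then $L_{\alpha_0}=a_*$, and $\alpha L_\alpha^2\ge\d\alpha/\alpha_0$ for $\alpha\ge\alpha_0$. For $\alpha=2^j\alpha_0\le2$, $j\ge0$, let
\[
\mc B_\alpha=\mc R(\rho^2L_\alpha,\rho^2\alpha L_\alpha).
\]
Let $\mc T(U)$ consist of the boxes $\tau\in\mc B_\alpha$, for all $\alpha$, that contain a point $\xi\in Q_0$ with $\alpha\le\alpha(\xi,U)<2\alpha$. These boxes cover $Q_0$. For such $\tau$ we have $|U_1|\le2L_\alpha$, and \eqref{ode} gives $\alpha(\cdot,U)\sim\alpha$ on $4\tau^+$, where $\tau^+=C\rho^{-1}\tau$. So the boxes $4\tau^+$, $\tau\in\mc T(U)$, have bounded overlap.

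Order all the boxes. Remove from each $\tau\in\mc T(U)$ the earlier members of $\mc T(U)$, and call the result $E$. For a given $\tau$, only $O(1)$ polygons $E$ occur as $U$ varies. We obtain
\[
\widehat{|g|^2}(\zeta)=\sum_{\tau\in\mc T(U)}Y_\tau(\zeta),\qquad Y_\tau(\zeta)=\widehat{g\overline{g_E}}(\zeta).
\]
Decompose the other factor $g$ by a fixed partition into polygons $E'\subset\tau'\in\mc B_\alpha$. Then $|Y_\tau|$ is bounded by $O(1)$ functions $|\widehat{g_{E'}\overline{g_E}}|$, where $\tau'$ meets $\tau+U$. We sort the pairs $(\tau,U)$ into three cases, and write $L=L_\alpha$.

\smallskip
\emph{Case 1: $\alpha\le\rho^{-5}\alpha_0$.} Here $\tau$ and $\tau'$ have sides comparable to $(a_*,\d/a_*)$. By Lemma \ref{tiles} with $a=c_1a_*$, the sum of these terms has $L^2$ norm $\lesssim\sum_\tau\|g_\tau\|_4^2\lesssim X$.

\smallskip
In the other two cases $\alpha>\rho^{-5}\alpha_0$. By Lemma \ref{geom}, the boxes $\tau$, $\tau'$ and $\tau^+$ are then allowed.

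\smallskip
\emph{Case 2: $|U_1|\le\rho L$.} Now $\tau'\subset\tau^+$, and $|\ell_c(U)/U_1|\sim\alpha$ at the center $c$ of $\tau$. So $U\in\Gamma_A$ in the coordinates of $\tau^+$. In those coordinates, the weight $w$ of a tile with first side $a_1$ is $O(w_\alpha(S))$, where
\[
w_\alpha(S)=\min(t,t^{-1}),\qquad t=a_1(\alpha/\d)^{1/2}.
\]
By \eqref{sec2} and polarization, the integral of $|Y_\tau|^2$ over these $\zeta$ is
\[
\lesssim X_{\tau^+}(g)\int_{S\subset4\tau^+}w_\alpha(S)\|g_S\|_4^2\,dS.
\]
For each $U$ we have $\sum_{\tau\in\mc T(U)}X_{\tau^+}(g)\lesssim X$. Hence $|\sum Y_\tau|^2\lesssim X\sum|Y_\tau|^2/X_{\tau^+}(g)$. Since $\sum_\alpha w_\alpha(S)\lesssim1$, this case contributes $O(X^2)$ to \eqref{goal}.

\smallskip
\emph{Case 3: $|U_1|>\rho L$.} We first rewrite \eqref{res} for a parallelogram in $Q_0$ with vertex $\xi$ and sides $U,V$, where $|U_2|\le2|U_1|$. Put $s=\ell_\xi(U)/U_1$, $x=V_1$ and $y=\ell_\xi(V)$. Let $\Delta$ be the oscillation of $n_1$ on the parallelogram. Expanding $U$ and $V$ in the basis $v_1(\xi),(0,1)$, and using \eqref{ode}, we get
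\begin{equation}\label{res2}
\begin{gathered}
(1+O(\eta))y+(1+O(\eta))sx=O(\Delta|x|+\d/|U_1|),\\
\Delta\lesssim\kappa(|U_1|+|x|)+\eta(|s|+|y|).
\end{gathered}
\end{equation}

We claim that only $O(1)$ terms of this case are nonzero at each $\zeta$. Suppose that $\xi\in\tau\in\mc B_\alpha$ and $\xi+V\in\tilde\tau\in\mc B_{\tilde\alpha}$ both contribute, with $\tilde\alpha\le\alpha$. Since $\d/|U_1|\le\alpha L$, \eqref{res2} gives $|y|\lesssim(\alpha+\kappa|x|)|x|+\alpha L$. Both $n_1(\xi)$ and $n_1(\xi+V)$ are within $O(\alpha)$ of $U_2/U_1$. By \eqref{ode} and regularity, $\kappa|x|\lesssim\alpha+\eta|y|$. It follows that $|x|\lesssim L$ and $|y|\lesssim\alpha L$. If $\alpha\le C\kappa$, then $\tilde\alpha\gtrsim\kappa|U_1|\gtrsim\rho\alpha$. If $\alpha>C\kappa$, then $|n_1(\xi+V)-n_1(\xi)|\lesssim\kappa+\eta\alpha$, and so $\tilde\alpha\sim\alpha$. This proves the claim.

Next fix a pair $\tau,\tau'$ occurring in this case. For $\xi\in4\tau$ and $\xi'\in4\tau'$, the vector $U'=\xi'-\xi$ satisfies $|U_1'-U_1|\lesssim\rho|U_1|$ and $|\ell_\xi(U'-U)|\lesssim\rho\alpha|U_1|$. Therefore
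\begin{equation}\label{pairs}
|U_1'|\gtrsim\rho L,\qquad\alpha(\xi,U')\sim\alpha.
\end{equation}
Let $V$ be a common frequency of $\tau$ and $\tau'$, with vertices $\xi\in\tau$ and $\xi'\in\tau'$. Apply \eqref{res2} with $U'$ in place of $U$. Here $|x|\lesssim\rho^2L$, $|y|\lesssim\rho^2\alpha L$ and $\Delta\lesssim\alpha$.

If $|x|\le\d/(\rho^2\alpha L)$, then $|y|\lesssim\d/(\rho^2L)$. After rescaling $\tau$, such $V$ are covered by \eqref{low}. Otherwise $\d/|U_1'|\lesssim\rho\alpha|x|$, so $y$ and $y'=\ell_{\xi'}(V)$ are both $O(\alpha|x|)$. They cannot both be smaller than $c\alpha|x|$ in modulus, if $c$ is a small constant. Indeed, we would have $|n_1(\xi')-n_1(\xi)|\le2c\alpha$, so $\kappa|U_1'|\lesssim(c+\eta)\alpha$ by \eqref{ode}. Then $\Delta\lesssim(c+\eta)\alpha$, while $|s|\sim\alpha$ by \eqref{pairs}. This contradicts \eqref{res2}.

Thus each remaining $V$ lies in $\Gamma_A$ in the coordinates of at least one of $\tau,\tau'$. Split the pairing \eqref{swap} accordingly. Estimate one factor by \eqref{sec2} or \eqref{low}, and the other by the definition of $D$. This gives
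\[
\|g_{E'}\overline{g_E}\|_2^2\lesssim D\,X_\tau(g)X_{\tau'}(g).
\]
By \eqref{pairs}, the sets $4\tau\times4\tau'$ have bounded overlap. So this case contributes $O(DX^2)$, and \eqref{goal} is proved.
\end{proof}

\subsection{The broad-narrow analysis for $p<4$}\label{subcrit}

Keep $\psi$ fixed. Let $D_p(t)$ be the least constant such that $\|g\|_p^2\le D_p(t)X_B(g)$ whenever $g$ lives over an allowed $B$ with $\hgt B\le t\d$. We show that, for large $K$ and $t\ge2$,
\begin{equation}\label{rec}
D_p(t)\le CD_p(t/K)+K^C\log t.
\end{equation}
Iterating with $K=C\exp\sqrt{\log t}$ gives $D_p(t)\le\exp(C\sqrt{\log t})$. With Lemma \ref{tiles}, this finishes the proof of Theorem \ref{quadthm}.

Rescale $B$ to $Q_0$. We may assume that $\d\le K^{-100}$, since otherwise the triangle inequality suffices. Put $\alpha=1/K$ and $L=L_\alpha\ge1/K$. Call two points \emph{close} if one lies in the null box with sides $(3L,3\alpha L)$ centered at the other, or in the analogous box with the coordinates exchanged. Points that are not close are at distance $\gtrsim K^{-2}$. For such points, let $\omega(\xi,\xi')$ be the line orthogonal to $\nabla\psi(\xi')-\nabla\psi(\xi)$. Write $\xi\to_i\xi'$ if this line is within angle $K^{-4}$ of $v_i(\xi)$. Call the pair \emph{good} if no arrow joins the two points.

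\begin{lemma}\label{ramsey}
Any $18$ points of $Q_0$, no two of them close, contain a good pair.
\end{lemma}

\begin{proof}
Suppose not. By Ramsey's theorem, four of the points are pairwise joined by arrows with the same index, say $1$. Three of these satisfy $\xi\to_1\xi'$, $\xi\to_1\xi''$ and $\xi'\to_1\xi''$. For $v=v_1(\xi)$, the values of $\partial_v\psi$ at the three points agree up to $O(K^{-4})$. So $\omega(\xi',\xi'')$ is within $O(K^{-2})$ of $v$, and $|n_1(\xi')-n_1(\xi)|\lesssim K^{-2}$. Write $\xi'-\xi=xv+(0,y)$. By \eqref{ode},
\[
\partial_v\psi(\xi')-\partial_v\psi(\xi)=(1+O(\eta))y+O(\kappa x^2),
\]
so $|y|\lesssim\kappa x^2+K^{-4}$. Then \eqref{ode} and regularity give $\kappa|x|\lesssim K^{-2}$. Hence $|x|\le2L$ and $|y|\le\alpha L$, so $\xi$ and $\xi'$ are close. This is a contradiction.
\end{proof}

Represent each $\tau\in\mc P_{K^{-20}}$ meeting $Q_0$ by a point of $\tau\cap Q_0$. Let $\tau,\tau'$ be a good pair. By \eqref{res}, a common frequency with $|V|\ge\d^{1/2}$ is within angle $O(K^{-18})$ of $\omega$. So it lies in $\Gamma_A$ in the coordinates of a fixed null box containing $\tau$, with sides between $K^{-20}$ and $CK^{-16}$. This box is allowed, and the same holds for $\tau'$. By \eqref{swap}, \eqref{low} and \eqref{sec1},
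\begin{equation}\label{bil}
\|h_\tau h'_{\tau'}\|_{p/2}\le K^C\log\d^{-1}\Big(\sum_\theta\|h_\theta\|_p^2\Big)^{1/2}\Big(\sum_\theta\|h'_\theta\|_p^2\Big)^{1/2}
\end{equation}
for $p=4$ and $h,h'$ living over $Q_0$. This also holds with thickness $C\d$, and hence for functions Fourier supported in a union of parallelepipeds, one over each $\theta$. It is trivial for $p=2$. Bilinear interpolation gives \eqref{bil} for $2\le p\le4$.

Let $\{E_i\}$ and $\{E_j'\}$ be polygonal partitions of $Q_0$, subordinate to $\mc B_\alpha$ and to its analogue $\mc B'_\alpha$ with the coordinates exchanged. A \emph{cluster} is a union of at most $C$ of these cells. Here $C$ is chosen so that the squares close to one of $17$ given squares always lie, within $Q_0$, in a cluster. Put $m_\tau=\max_Z|g_{\tau\setminus Z}|$, where $Z$ runs over the $K^{O(1)}$ clusters.

At a given point of $\R^3$, choose squares $\tau_1,\tau_2,\dots$ successively. Each one maximizes $m_\tau$ among the squares not close to an earlier one. Remove the cluster determined by the first $17$ choices, or by all of them if there are fewer. Every remaining square has $m_\tau\le m_{\tau_{18}}$. So Lemma \ref{ramsey} gives
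\[
|g|\le\max_Z|g_Z|+K^C\max_{\tau,\tau'\text{ good}}(m_\tau m_{\tau'})^{1/2}.
\]
By \eqref{bil} and Lemma \ref{tiles}, the last term has squared $L^p$ norm at most $K^C\log(\d^{-1})X(g)$. By inclusion-exclusion, $g_Z$ is a signed sum of $O(1)$ functions $g_{E_i}$, $g_{E_j'}$ and $g_{E_i\cap E_j'}$. We have $\sum_j\|h_{E_j'}\|_p^p\lesssim\|h\|_p^p$, by interpolation between $L^2$ and $L^\infty$ with smooth cutoffs. Hence
\[
\big\|\max_Z|g_Z|\big\|_p^2\lesssim\sum_{B'\in\mc B_\alpha\cup\mc B_\alpha'}\|g_{B'}\|_p^2\lesssim D_p(t/K)X(g),
\]
because these boxes are allowed and have height at most $1/K$. This proves \eqref{rec}.

\section{General polynomials}\label{general}

We say that a polygon $R$ \emph{splits} into finitely many polygons $R_i\subset R$ if they cover $R$ with bounded overlap, and
\[
\|f_R\|_p^2\lesssim\sum_i\|f_{R_i}\|_p^2,\qquad2\le p\le4,
\]
for the functions under discussion. Splittings can be composed $O(1)$ times. A splitting of a larger polygon induces one of $R$ by intersection. A triangle is the union of three parallelograms, so bounded pieces can always be taken to be parallelograms.

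A function $h$ is \emph{steady} on a set if $\sup|h|\lesssim\inf|h|$ there. A polynomial that is steady on a parallelogram $R$ is steady on $(1+c)R$, for some $c\gtrsim1$.

\subsection{Lossless decoupling in the plane}

In this subsection $f$ is arbitrary, and $(x,y)$ are two of the frequency coordinates. Let $1\le\gamma''\le M$ on $[0,1]$, where $M\lesssim1$, and let $n\ge0$. For a dyadic interval $J$ with $|J|\ge2^{-n}$, let $l_J$ be the tangent to $\gamma$ at its midpoint, and put
\[
T_J=\{(x,y):x\in J,\ |y-l_J(x)|\le M|J|^2\}.
\]
If $|J|=2^{-n}$, let $\Omega_J=T_J$. Otherwise let $\Omega_J=T_J\setminus(T_{J'}\cup T_{J''})$, where $J',J''$ are the halves of $J$. In that case $T_{J'},T_{J''}\subset T_J$, and
\begin{equation}\label{layer}
\tfrac7{32}M|J|^2\le|y-\gamma(x)|\le\tfrac98M|J|^2\quad\text{on }\Omega_J.
\end{equation}
The upper bound holds on all of $T_J$.

\begin{lemma}\label{whit}
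The set $T_{[0,1]}$ splits into the $\Omega_J$, uniformly in $n$.
\end{lemma}

\begin{proof}
The $\Omega_J$ form a partition, so by interpolation we may take $p=4$. Put $f_J=f_{\Omega_J}$, $F_J=f_{T_J}$ and $m_J=\sum_{I\subset J}\|f_I\|_4^2$. Let $D\ge1$ be the least constant with $\|F_J\|_4^2\le Dm_J$ for all $J$ and $f$. Write $I\approx I'$ if $|I|=|I'|$ and $\operatorname{dist}(I,I')\le K|I|$, where $K$ is a large constant. A Whitney pair is a pair $I\not\approx I'$ whose parents satisfy $\approx$. With all intervals contained in $J$, we have $|F_J|^2=W_J+Z_J$, where
\[
W_J=\sum_{\text{Whitney}}F_I\overline{F_{I'}},\qquad Z_J=\sum_{I\approx I'}\big(f_I\overline{F_{I'}}+F_I\overline{f_{I'}}-f_I\overline{f_{I'}}\big).
\]

We claim that $\|Z_J\|_2\lesssim D^{1/2}m_J$. Let $G_{I'}$ be the sum of $F_{I''}$ over the four quarters $I''$ of $I'$, or zero if these are shorter than $2^{-n}$. Up to products $f_I\overline{f_{I''}}$ of total $L^2$ norm $O(m_J)$, the function $Z_J$ equals $2\operatorname{Re}\sum_{I\approx I'}f_I\overline{G_{I'}}$. By \eqref{layer}, a frequency $(u,v)$ of $f_I\overline{G_{I'}}$ satisfies
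\[
|u|\lesssim|I|,\qquad|v-\gamma(x)+\gamma(x-u)|\sim|I|^2\quad\text{for some }x\in I.
\]
The function $\gamma(x)-\gamma(x-u)$ is $M|u|$-Lipschitz. So if two pairs with $I_1'\subset I_2'$ share a frequency, then $|I_2|^2\lesssim|I_1||I_2|$, and their lengths are comparable. Hence $\sum m_{I'}\lesssim m_J$, where the sum is over the pairs sharing a given frequency. By the Cauchy--Schwarz inequality,
\[
\Big\|\sum_{I\approx I'}f_I\overline{G_{I'}}\Big\|_2^2\lesssim m_J\sum_{I\approx I'}\frac{\|f_I\|_4^2\|G_{I'}\|_4^2}{m_{I'}}\lesssim Dm_J^2.
\]
This proves the claim.

For a Whitney pair, a frequency of $F_I\overline{F_{I'}}$ has $|u|\sim K|I|$. Its slope $v/u$ is within $3M|I|$ of a value of $\gamma'$ on the convex hull of $I\cup I'$. So these products have boundedly overlapping Fourier supports. The same remark shows that $W_I$ and $W_{I'}$ are orthogonal, if $K$ is large. Therefore
\[
\|F_I\overline{F_{I'}}\|_2^2=\langle Z_I,|F_{I'}|^2\rangle+\langle W_I,Z_{I'}\rangle\lesssim D^{3/2}m_Im_{I'}.
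\]
Summing gives $\|W_J\|_2^2\lesssim D^{3/2}m_J^2$. Thus $D^2\lesssim D^{3/2}$.
\end{proof}

The last generation alone gives the classical C\'ordoba--Fefferman estimate: the $O(h^2)$-neighborhood of a graph with $|\gamma''|\sim1$ decouples into intervals of length $h$ with a bounded constant. We call this \emph{curve decoupling}.

\begin{lemma}\label{oned}
Let $h$ be real analytic on a bounded open interval $I$, and algebraic of degree $O(1)$. For every $\sigma>0$, the strip $I\times\R$ splits into strips $J\times\R$ such that $|J|\le\sigma$ or $h$ is steady on $J$. The constants do not depend on $\sigma$.
\end{lemma}

\begin{proof}
We may assume that $\sum_ja_j(x)h^j=0$, where the $a_j$ are polynomials and $a_0\ne0$. Consider the endpoints of $I$ and the real parts of the roots of the nonzero $a_j$. Decompose $I$ dyadically according to the distance from these $O(1)$ points, stopping at length $\sigma$. This is a splitting by the Littlewood--Paley theorem. Apart from the final short intervals, all $a_j$ are steady on each $J$. At every point of such a $J$, the two largest terms $|a_jh^j|$ are comparable. So $|h|$ is comparable to one of $O(1)$ fixed numbers. By continuity $h$ is steady.
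\end{proof}

The next lemma is a lossless counterpart of \cite[Theorem 3.1]{LY}, and we borrow the induction on the degree from there.

\begin{lemma}\label{twod}
Let $P$ be a polynomial of degree $O(1)$, and let $\sigma>0$. Every parallelogram $R$ splits into parallelograms $R'$ such that $|R'|\le\sigma$ or $P$ is steady on $R'$. The constants do not depend on $\sigma$.
\end{lemma}

\begin{proof}
Constant polynomials are steady. Otherwise choose $e$ with $\partial_eP\ne0$. By induction we may assume that $\partial_eP$ is steady on $R$. Map $R$ to a square, rotate $e$ to the vertical direction, and cover by $O(1)$ small axis-parallel squares. This reduces us to the case $P_y\sim1$ on $Q_0$.

Cut $[-1,1]$ at the isolated zeros of $P(x,\pm1)$. Over each resulting open interval we have $|P(x,y)|\sim|y-\gamma(x)|$. Here $\gamma$ is the root of $P(x,\cdot)$ if $P(x,-1)<0<P(x,1)$, and $\gamma=\mp1-P(x,\mp1)$ if $\pm P(x,\mp1)\ge0$. By implicit differentiation and elimination, $\gamma''$ is algebraic of bounded degree. Apply Lemma \ref{oned} to it, with a threshold so small that the short intervals give pieces of area at most $\sigma$.

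On each other interval, an affine map reduces us to $x\in[0,1]$ and one of two cases. If $\gamma=0$, apply the Littlewood--Paley theorem in $y$. Otherwise $1\le\gamma''\le M$ and $l_{[0,1]}=0$. Then apply the Littlewood--Paley theorem on $|y|>M$, and Lemma \ref{whit} with $n$ large on $|y|\le M$. On each piece, either $y-\gamma(x)$ is steady or the area is as small as we wish.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use the following result.

\begin{theorem}[{Li--Yang \cite[Theorem 3.2]{LY}}]\label{LYthm}
There is $\alpha=\alpha(d)\in(0,1]$ with the following property. Let $\phi$ be a polynomial of degree at most $d$, with $O(1)$ coefficients and no affine part. If the coefficients of its Hessian determinant are bounded by $\nu\in(0,1)$, then after a rotation $\phi=P_1(x)+\nu^\alpha P_2(x,y)$, where $P_1,P_2$ are polynomials with $O(1)$ coefficients.
\end{theorem}

We will split $[0,1]^2$ into polygons of two kinds. Those of the first kind are $(\phi,O(\d))$-flat. Those of the second kind lie in a parallelogram which rescales to the situation of Theorem \ref{quadthm}. This parallelogram has diameter $O(1)$, so the rescaled thickness is $\gtrsim\d$. We then apply Theorem \ref{quadthm}, intersect its family with the polygon, and write each intersection as a union of $O(1)$ parallelograms.

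Finally, if a $(\phi,O(\d))$-flat parallelogram is mapped to $Q_0$, the Hessian of $\phi$ becomes $O(\d)$. So cutting it into $O(1)$ congruent parts makes it $(\phi,\d)$-flat. It remains to construct the splitting. We may assume that $\phi$ is not affine.

\subsection*{Step 1. Making four polynomials steady}

Let $H$ be the Hessian matrix of $\phi$, let $G=\det H$, and fix $e$ with $\partial_e^2\phi\ne0$. Let $\mc J$ be the rotation by $\pi/2$, so that $(\mc JH)^2=-G\cdot\mathrm{Id}$. Where $G<0$, the vectors
\[
u_\pm=(\sqrt{-G}\pm\mc JH)e
\]
lie in the two eigenlines of $\mc JH$, which are the null lines of $H$. Put $k_\pm=D^3\phi(u_\pm,u_\pm,u_\pm)$. Then $k_\pm=P_3\sqrt{-G}\pm P_4$ for some polynomials $P_3,P_4$. Therefore
\begin{equation}\label{four}
G,\qquad\partial_e^2\phi,\qquad k_+^2+k_-^2,\qquad k_+k_-
\end{equation}
are polynomials. Apply Lemma \ref{twod} to each of them in turn, with $\sigma=\d^2$.

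A piece of area at most $\d^2$ has width at most $\d$. On it $\phi=P(x)+O(\d)$, where $x$ is the coordinate along its long side and $P$ is a polynomial with bounded coefficients. Lemma \ref{oned} for $P''$, followed by curve decoupling, splits it into parallelograms on which $\phi$ is within $O(\d)$ of an affine function. These are of the first kind. On all other pieces the functions \eqref{four} are steady. They stay steady on the slight enlargements used below.

\subsection*{Step 2. Making the size of the Hessian steady}

As in the proof of Lemma \ref{twod}, we reduce to $|\phi_{yy}|\sim1$ on $Q_0$. Put $p_1(x)=\phi_{xy}(x,0)$ and $p_2(x)=\phi_{xx}(x,0)$. Since all derivatives of $\phi_{yy}$ are bounded,
\begin{equation}\label{hess}
\phi_{xy}=p_1+O(1),\qquad\phi_{xx}=p_2+yp_1'+O(1).
\end{equation}
Apply Lemma \ref{oned} to $p_1$ and $p_2$, and rescale each interval to $[-1,1]$. If the threshold is small enough, each new $p_i$ is either steady or $O(1)$. We still have $|\phi_{yy}|\sim1$ and \eqref{hess}. Hence $|H|\sim1+\|p_1\|_\infty+\|p_2\|_\infty$ throughout $Q_0$. Remove the affine part, and divide $\phi$ and the thickness by this number. Now $|H|\sim1$. Call the new thickness $\d'$.

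\subsection*{Step 3. A bounded iteration}

Let $\sigma=\d'+\sup_{Q_0}|\det H|$, in the current coordinates. If $\sigma\gtrsim1$, go to Step 4. Otherwise apply Theorem \ref{LYthm}, and cover again by $O(1)$ small axis-parallel squares. We may then assume that $\phi=P_1(x)+O(\e)$ in $C^3$, where $\e=\sigma^\alpha$. In particular $|\phi_{xx}|\sim1$. The function $w=-\phi_{xy}/\phi_{xx}$ satisfies $w,\nabla w=O(\e)$. A direct computation gives
\[
w_y+ww_x=-\phi_{xx}^{-1}\,\partial_x(\det H/\phi_{xx})=O(\sigma).
\]

An \emph{$h$-plank} is a set $\{|x'|\le h,\ |y|\le1\}$, where $x'=x-x_0-w_0y$ and $w_0=w(x_0,0)$. By Gronwall's inequality, $w-w_0=O(\sigma)$ on its axis. So $w-w_0=O(\e h+\sigma)$ on the plank. In the coordinates $(x',y)$, the entries of the Hessian are
\begin{equation}\label{entries}
\phi_{xx},\qquad\phi_{xx}(w_0-w),\qquad\phi_{xx}(w_0-w)^2+\det H/\phi_{xx}.
\end{equation}
It follows that $\phi=\phi(x_0+x',0)+cy+O(\e h^2+\sigma)$ on the plank, for a constant $c$. Curve decoupling splits the plank into parallel strips of width $h'=(\e h^2+\sigma)^{1/2}$. Each of them lies in an $O(h')$-plank.

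To start, curve decoupling splits $Q_0$ into vertical strips that lie in $O(\e^{1/2})$-planks. We then iterate, in the manner of Pramanik and Seeger \cite{PS}. Each step gains the same factor $\e^{1/2}$, so after $O(1/\alpha)$ steps we have $h\sim\sigma^{1/2}$. Rescale such a plank to $Q_0$, and divide by $\sigma$. By \eqref{entries}, the new Hessian is $O(1)$, and the new value of $\sigma$ is $\gtrsim1$.

\subsection*{Step 4. Normal form}

If the thickness is now $\gtrsim1$, the piece is of the first kind. Otherwise $|\det H|\sim1$, since $G$ is steady. Cover the piece by $O(1)$ small parallelograms, each of which rescales to an $\eta$-normal phase $\psi$, up to sign. Choose them so small that each function in \eqref{four} varies by at most a factor $2$ on the fourfold dilate.

It remains to check regularity in the hyperbolic case. Observe that if $a^2+b^2$ and $ab$ are steady on a connected set, and $a,b$ are continuous, then $a$ and $b$ are steady. Indeed, the larger and the smaller of $|a|,|b|$ are steady, and continuity does the rest. In particular $k_\pm$ are steady.

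Transport $e$ and $u_\pm$ to the new coordinates, and write $u_+=\lambda_+v_1$ and $u_-=\lambda_-v_2$, relabeling if necessary. Since $u_++u_-=2\sqrt{-G}\,e$, we have
\[
\lambda_+^2+\lambda_-^2\sim|G||e|^2,\qquad|\lambda_+\lambda_-|\sim|G\,\partial_e^2\psi|\ne0.
\]
So $\lambda_\pm$ are steady. By \eqref{cubic}, $|\kappa_1|$ and $|\kappa_2|$ are comparable to a constant multiple of $|k_+/\lambda_+^3|$ and $|k_-/\lambda_-^3|$ respectively. All constants in these comparisons are absolute, and they determine $A_0$. Thus $\psi$ is regular, and Theorem \ref{main} is proved. \qed

\section{Proofs of Corollaries \ref{smooth} and \ref{discrete}}\label{cors}

\begin{proof}[Proof of Corollary \ref{smooth}]
We use Taylor approximation, as in \cite[Section 2.3]{LY}. Cut $[0,1]^2$ into $n\sim_\phi\d^{-2/k}$ equal squares $Q$. Take them so small that the remainder $r$ of the Taylor polynomial of degree $k-1$ satisfies $|r|+|\nabla r|\operatorname{diam}Q\le\d/8$ on $Q$. Interpolation between $L^2$ and $L^\infty$ gives
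\[
\|f\|_p\lesssim n^{\frac12-\frac1p}\Big(\sum_Q\|f_Q\|_p^2\Big)^{1/2}.
\]
Apply Theorem \ref{main}, after rescaling, to each Taylor polynomial on $Q$ with thickness $2\d$. Subdivide the resulting parallelograms so that they are $\d/2$-flat for that polynomial. They are then $(\phi,\d)$-flat. For smooth $\phi$, take $k>1/\e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{discrete}]
We argue as in \cite[Section 4]{GMO}. By H\"older's inequality we may take $p=4$. Multiply the sum by a Schwartz function adapted to $B$, of modulus at least one on $B$, and with Fourier support in the $\d^d$-ball at the origin. Apply Theorem \ref{main}, rescaled to $[-1,2]^2$, with thickness $C_\phi\d^d$. By compactness, $\max_{2\le j\le d}|\partial_v^j\phi|\gtrsim_\phi1$ on this square for all unit vectors $v$. So the flat parallelograms have diameter $O_\phi(\d)$, and each $f_S$ involves $O_\phi(1)$ frequencies of $Z$.

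Let $t_{\xi,S}$ be the proportion of the $\d^d$-disc around $\xi$ that lies in $S$. By the Hausdorff--Young inequality, $\|f_S\|_4^2\lesssim_\phi|B|^{1/2}\sum_\xi|a_\xi|^2t_{\xi,S}^{3/2}$. Finally, $\sum_St_{\xi,S}\lesssim_\phi\log\d^{-1}$.
\end{proof}

\section{Appendix: Sharpness of Theorem \ref{main}}

We prove Theorem \ref{sharp}. The test functions are of the type used in \cite[Section 5]{GMO} to rule out partitions. Suppose that $\phi$ is within $\d/2$ of an affine function $l$ on a rectangle $R\subset[0,1]^2$. Let $\widehat f$ be the indicator function of $\{\xi\in R,\ |t-l(\xi)|\le\d/2\}$. Then $\|f\|_4\sim(\d|R|)^{3/4}$, and the Hausdorff--Young inequality gives $\|f_S\|_4\le(\d|S\cap R|)^{3/4}$. Hence
\begin{equation}\label{test}
1\lesssim D^2\sum_S\big(|S\cap R|/|R|\big)^{3/2}.
\end{equation}

\begin{proof}[Proof of (1)]
Let $S$ be convex and flat, with projections of lengths $a,b$ on the two axes. Flatness says that $|U_1U_2|\le\d$ on the closure of $S-S$. This convex set contains vectors $(a,y)$ and $(x,b)$. If $ab\ge2\d$, then $|x|\le a/2$ and $|y|\le b/2$, and their midpoint shows that $ab\le16\d$. So for a dyadic rectangle $R$ with sides $s$ and $\d/s$,
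\[
|S\cap R|\le\min(a,s)\min(b,\d/s)\le16\d\min(a/s,s/a).
\]
Sum \eqref{test} over all dyadic rectangles of area $\d$ in $[0,1]^2$. We obtain
\[
\frac{\log\d^{-1}}\d\lesssim D^2\sum_S\frac{|S\cap[0,1]^2|}\d\sum_{s\text{ dyadic}}\min(a/s,s/a)^{1/2}\lesssim\frac{D^2\Omega}\d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (2)]
Let $\d_j=2^{-j^2}$ and $N_j=4^jF(\d_j)^2$. Let $\chi$ be smooth, supported in $[0.9,1.2]$, and equal to one on $[1,1.1]$. The series
\[
\phi(\xi)=\tfrac12\sum_{j\ge1}\d_j\chi(2^j\xi_1)\cos(N_j\xi_1)
\]
converges in every $C^k$. Take $\d=\d_j$ and $R=[2^{-j},1.1\cdot2^{-j}]\times[0,1]$.

Let $S$ be convex and flat, and let $a$ be the horizontal width of $S\cap R$. If $a\ge10/N_j$, then $S\cap R$ contains a point where $|\partial_1\phi|=\d N_j/2$. Flatness then forces $a\lesssim1/N_j$. So in all cases $|S\cap R|/|R|\lesssim2^j/N_j$. Now \eqref{test} gives $D^2\Omega\gtrsim2^{j/2}F(\d_j)$, which proves the claim for large $j$.
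\end{proof}

\end{document}
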